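# Equations in virtually compact special groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Diophantine problem is decidable in every virtually compact special group. In particular it is decidable in every group commensurable with a right-angled Artin or Coxeter group. The group itself is not assumed to act on a cube complex.

## Introduction

The *Diophantine problem* for a finitely generated group $G$ asks for an algorithm deciding whether a finite system of equations with constants in $G$ has a solution. Makanin [Mak] solved it for free groups, Rips and Sela [RS] for torsion-free hyperbolic groups, and Dahmani [Dah] for toral relatively hyperbolic groups. Diekert and Muscholl [DM] solved it for right-angled Artin groups, and Diekert and Lohrey [DL] treated graph products.

Finite extensions are harder, because an equation over the larger group becomes an equation twisted by automorphisms. Dahmani and Guirardel [DG] dealt with virtually free and hyperbolic groups. Ciobanu, Holt and Rees [CHR] dealt with groups that are virtually direct products of hyperbolic and abelian groups. In virtually special groups, Lohrey and Zetzsche [LZ] solved equations whose unknowns are exponents. As far as I know, the general problem has remained open even for finite extensions of right-angled Artin groups.

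There are two obstacles. A finite extension of a compact special group need not act geometrically on any CAT(0) cube complex [Hag]. Also, automorphisms such as $(f,z)\mapsto(f,z+\lambda(f))$ of $F_2\times\mathbb Z$ involve the abelianisation, and equations with abelianisation constraints are undecidable in general [CG]. The following appears as Theorem 7.4.

**Theorem A.** *If $G$ has a finite-index subgroup which is the fundamental group of a compact special cube complex, then the Diophantine problem for $G$ is decidable.*

**Corollary B.** *The Diophantine problem is decidable in every group abstractly commensurable with a finitely generated right-angled Artin or Coxeter group.*

Compactness is needed, since $F_2\times F_2$ has finitely generated subgroups with unsolvable conjugacy problem [Mil]. Our algorithm depends on $G$, and we do not treat inequations.

In Sections 2 and 3 we construct a hierarchy of subgroups invariant under the whole of $G$. In Sections 4 to 6 we lift equations at one level of this hierarchy to virtually free groups. The algorithm, in Section 7, descends the hierarchy until only linear equations remain.

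Cylinders and slices are due to Rips and Sela [RS], and the lift to a virtually free group follows [DG]. Stable cylinders in other settings are constructed in [PSZ]. Parabolic subgroups of special groups are studied by Fioravanti [Fio]. Our projections are modelled on those of [BHS], and Section 5 adapts a fixed point argument for quasi-median graphs (see [Gen]).

**Conventions.**

- A CAT(0) cube complex is identified with its vertex set, and its geodesics are edge paths.
- 'Bounded' means bounded in terms of $G$ and the choices fixed for it.

## 1. Results from previous papers

In a CAT(0) cube complex, $\mathcal W(x,y)$ is the set of hyperplanes separating $x$ from $y$, $I(x,y)$ is the interval, and $\mu$ is the median. We use the following standard facts; see [BHS, Bow13].

- Order $\mathcal W(x,y)$ by putting $J<J'$ if $J$ separates $x$ from $J'$. Two elements are incomparable exactly when they cross. The order-convex subsets are the sets $\mathcal W(v,w)$ with $x,v,w,y$ in this order on a geodesic.
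- The gate map $\pi_R$ to a convex set $R$ preserves medians and convexity. The set $\mathcal W(\pi_Rx,\pi_Ry)$ consists of the members of $\mathcal W(x,y)$ crossing $R$.
- Finitely many pairwise intersecting convex sets in a median algebra have a common point (Helly's property).
- The median subalgebra generated by $r$ vertices has at most $2^{2^r}$ elements and is the vertex set of a finite CAT(0) cube complex. Its squares are *rectangles*: opposite sides have the same hyperplanes, and these cross all the hyperplanes of the other two sides.

Let $A$ be a right-angled Artin group. For a set $B$ of standard generators, put $A_B=\langle B\rangle$, and let $B^\perp$ be the set of other generators commuting with all of $B$. Conjugates of the groups $A_B$ are *parabolic*. A non-empty $B$ is *irreducible* if it has no partition into two non-empty sets commuting with each other.

**Proposition 1.1** ([AM, Section 3], [MO, Section 6], [Ser]).

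1. *Parabolic subgroups are closed under intersections and contain all roots of their elements. Their chains have bounded length. Each $L\le A$ lies in a least parabolic subgroup $\mathrm{Pc}(L)$.*
2. *The normaliser of $A_B$ is $A_B\times A_{B^\perp}$.*
3. *If $\mathrm{Pc}(L)=A_B$ with $B$ irreducible, then some $g\in L$ has $\mathrm{Pc}(\langle g\rangle)=A_B$. Its centraliser is the product of a cyclic subgroup of $A_B$ with $A_{B^\perp}$.*
4. *An element and its non-zero powers have the same centraliser.*

**Theorem 1.2** ([HW]). *The fundamental group of a compact special cube complex embeds in some $A$ so as to act cocompactly on a convex subcomplex of the universal cover of the Salvetti complex.*

**Proposition 1.3** ([Bow14, Proposition 3.1]). *Suppose each pair $x,y$ of vertices of a connected graph lies in a chosen connected subgraph $\eta(x,y)$. Suppose that the triangles so formed are uniformly thin, and that $\eta(x,y)$ has uniformly bounded diameter when $d(x,y)\le1$. Then the graph is hyperbolic, and $\eta(x,y)$ is uniformly Hausdorff close to any geodesic from $x$ to $y$.*

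**Theorem 1.4** ([DG]). *There is an algorithm which, given a finite presentation of a virtually free group and a finite system of equations with rational constraints, decides whether there is a solution.*

The only constraints we need are cosets of finite-index subgroups.

## 2. Canonical subgroups

Fix $G$ as in Theorem A. By Theorem 1.2 it has a finite-index normal subgroup $H$, embedded in some $A$, which acts cocompactly on a convex subcomplex $X$.

Subdivide $X$ cubically, replacing each generator $a$ by two non-commuting generators $a',a''$ which inherit the commutation relations of $a$. The result is convex for the new Artin group. So we may assume that no vertex of $X$ meets two edges with the same label.

A *region* is a set $R=X\cap xA_B$ with $x\in X$. Its group is $H_R=H\cap xA_Bx^{-1}$. A *parabolic subgroup of $H$* is the intersection of $H$ with a parabolic subgroup of $A$.

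**Lemma 2.1.**

1. *There are finitely many $H$-orbits of regions with a chosen vertex, and $H_R$ acts cocompactly on $R$.*
2. *If $B$ is partitioned into two sets commuting with each other, then $R$ is the product of the two corresponding regions. The product of their groups has finite index in $H_R$.*
3. *Every parabolic subgroup $P$ of $H$ is the group of a region $X\cap xA_B$ with $xA_Bx^{-1}=\mathrm{Pc}(P)$. We call this region a core of $P$.*
4. *All cores of $P$ are crossed by the same hyperplanes. The group $P^\perp=H\cap xA_{B^\perp}x^{-1}$ preserves both sides of each of them, and $P\times P^\perp$ has finite index in the normaliser of $P$ in $H$.*

*Proof.* An element of $H$ taking one vertex of $R$ to another lies in $H_R$. This gives (1). A convex subset of a product is a product, which gives (2).

For (3), let $\mathrm{Pc}(P)=gA_Bg^{-1}$, and choose $x\in X$ and the representative $g$ to be a closest pair between $X$ and $gA_B$. For $p\in P$, the pair $px,pg$ is also closest. So every member of $\mathcal W(g,pg)$ crosses every member of $\mathcal W(x,g)$. Each letter of $B$ occurs in some $g^{-1}pg$, so $x^{-1}g$ centralises $A_B$.

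For (4), apply Proposition 1.1(2), and then (2) to $B\cup B^\perp$. ∎

In particular there are finitely many conjugacy classes of parabolic subgroups of $H$. The lemma also applies with $P$ and its core in place of $H$ and $X$.

Let $P$ be parabolic in $H$, and translate so that $x=1$. Split $B$ into irreducible sets commuting with each other. Let $B_1,\dots,B_m$ be those for which $P_i=H\cap A_{B_i}$ is non-abelian, and let $B_0$ be the union of the others. Put $P_0=H\cap A_{B_0}$, and let $p_i\colon P\to A_{B_i}$ be the projections. The product of the $P_i$ has finite index in $P$. By Proposition 1.1, $\mathrm{Pc}(P_i)=A_{B_i}$ and $p_0(P)$ is abelian.

**Lemma 2.2.** *Let $L$ be normal in $P$, with $p_i(L)\ne1$ for some $i\ge1$. Then $L\cap P_i$ has parabolic closure $A_{B_i}$ and trivial centraliser in $A_{B_i}$.*

*Proof.* By Proposition 1.1(3) and (4), a non-abelian group with closure $A_{B_i}$ has trivial centraliser there. So $L'=[L,P_i]$ is a non-trivial normal subgroup of $P_i$, contained in $L$. The normaliser of $\mathrm{Pc}(L')$ is parabolic and contains $P_i$. As $B_i$ is irreducible, $\mathrm{Pc}(L')=A_{B_i}$. If $L'$ were abelian it would be cyclic, hence central in $P_i$ by Proposition 1.1(4), which is impossible. ∎

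Thus the centraliser $C_P(L)$ of a normal subgroup $L$ is the intersection of the groups $\ker p_i$ with $i\ge1$ and $p_i(L)\ne1$. It is therefore parabolic. The centre of $P$ is $Z=P_0$.

**Definition 2.3.** A subgroup $P\le H$ is *canonical* if $gPg^{-1}$ is parabolic in $H$ for all $g\in G$. The *closure* $\overline L$ of $L\le H$ is the least canonical subgroup containing $L$.

Canonical subgroups include $1$ and $H$, and are closed under intersection. Let $P$ be canonical. The centraliser in $P$ of a normal subgroup is canonical, by the observation above applied to each $gPg^{-1}$.

Put $Q_0=Z$, and $Q_i=\overline{P_i}$ for $i\ge1$. Then $Q_i$ is normal in $P$ and centralises every $P_j$ with $j\ne i$. So $Q_i\le A_{B_0}A_{B_i}$, and distinct $Q_i$ commute. By Lemma 2.2, $Q_1,\dots,Q_m$ are exactly the minimal non-central canonical normal subgroups of $P$. They are therefore respected, up to order, by conjugation in $G$. So are the subgroups $\ker p_i=C_P(Q_i)$ for $i\geq 1$.

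Call a non-abelian $P$ *rigid* if $P=Q_1$, in which case $m=1$. Otherwise call it *decomposable*; then all the $Q_i$ are proper.

**Example 2.4.** Let $H=\langle a,b,c,d\mid[a,b],[b,c],[c,d]\rangle$. Let $G$ be its semidirect product with the involution that sends $a\mapsto ab$ and $b\mapsto b^{-1}$, and fixes $c$ and $d$. The parabolic subgroup $\langle a\rangle$ has closure $\langle a,b\rangle$. The subgroup $\langle b,d\rangle\times\langle c\rangle$ is decomposable. The isomorphic subgroup $\langle a,c\rangle\times\langle b\rangle$ is rigid, because its first factor is not canonical.

Two subgroups are *orthogonal* if they commute elementwise and lie in conjugates of $A_C$ and $A_{C'}$ with $C\cap C'=\emptyset$.

**Lemma 2.5.** *Let $D,D'\le H$ be orthogonal.*

1. *Suppose they lie in a canonical $P$, and both have non-trivial image under $p_i$ for some $i\ge1$. Then $\overline{ZDD'}\ne P$.*
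2. *The closures $\overline D$ and $\overline{D'}$ commute.*

*Proof.* (1) Call $L\le P$ *flat* if every element of $p_i(L)$ has non-cyclic centraliser in $p_i(P)$. The group $ZDD'$ is flat, since $p_i(D)$ and $p_i(D')$ commute and intersect trivially. The group $P$ is not flat, by Proposition 1.1(3).

We claim that $H\cap\mathrm{Pc}(L)$ is flat if $L$ is. Each element of its image under $p_i$ has a power in $K=H\cap\mathrm{Pc}(p_iL)$. Moreover $\mathrm{Pc}(K)=\mathrm{Pc}(p_iL)$, which is conjugate to some $A_C$. We may assume $C\neq\emptyset$.

If $C$ is reducible, then $K$ is virtually a product of two infinite groups, and the claim follows. If $C$ is irreducible, choose $g\in p_i(L)$ as in Proposition 1.1(3). Its centraliser in $p_i(P)$ is non-cyclic, so it meets the corresponding conjugate of $A_{C^\perp}$ non-trivially. That conjugate commutes with $K$ and intersects it trivially. The claim follows again.

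The claim also holds in each $gPg^{-1}$. Apply the operations
$$L\longmapsto g^{-1}\bigl(H\cap\mathrm{Pc}(gLg^{-1})\bigr)g$$
repeatedly, with $g$ cycling through coset representatives of $H$. They preserve flatness. As chains of parabolic subgroups are bounded, they stabilise at $\overline L$. This proves (1).

(2) Apply (1) to $P=\overline{DD'}$. For each $i\ge1$, one of $D,D'$ lies in the canonical subgroup $\ker p_i$, and so does its closure. Since $p_0(P)$ is abelian, the closures commute. ∎

**Lemma 2.6.** *If $P$ is rigid and $K<P$ is a proper canonical subgroup, then $\overline{KZ}\ne P$.*

*Proof.* We have $\mathrm{Pc}(KZ)=A_{B_0}\times\mathrm{Pc}(p_1K)$, and the second factor lies in $\mathrm{Pc}(K)$. By Lemma 2.1, $KZ$ has finite index in $K^+=H\cap\mathrm{Pc}(KZ)$. So $K^+$ is the set of elements of $H$ with a non-zero power in $KZ$. The same description holds after conjugation by $G$, so $K^+$ is canonical. If $K^+=P$, then $K$ contains $P_1$ and hence $Q_1=P$. ∎

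## 3. Relative metrics

To the hyperplane $J$ dual to an edge $(g,ga)$ associate the element $r_J=gag^{-1}$. If $B$ is the set of labels of $\mathcal W(x,y)$, then the elements $r_J$ with $J\in\mathcal W(x,y)$ generate $xA_Bx^{-1}$. We say that $(x,y)$ *spans* the region $X\cap xA_B$, and write $H(x,y)$ for its group. The *type* of $(x,y)$ is $\overline{H(x,y)}$.

The type depends only on $\mathcal W(x,y)$, and is monotone in this set. Adjacent vertices have trivial type, because of our subdivision. If all of $\mathcal W(x,y)$ crosses all of $\mathcal W(x',y')$, then $H(x,y)$ and $H(x',y')$ are orthogonal.

Let $P$ be canonical with core $R$. A *family* $\mathcal L$ is a non-empty set of canonical subgroups of $P$, closed under $P$-conjugation and under passing to canonical subgroups. Let $d_{\mathcal L}$ be the graph metric on $R$ in which a pair is joined when its type lies in $\mathcal L$.

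Suppose that $P$ is normal of finite index in a group $E$ preserving $\mathcal L$. The *relative metric* on $E$ is the word metric for a finite generating set together with representatives of the $P$-conjugacy classes in $\mathcal L$.

**Lemma 3.1.**

1. *Gate maps to convex subsets of $R$ are $1$-Lipschitz for $d_{\mathcal L}$.*
2. *The distance $d_{\mathcal L}(x,y)$ is realised by a sequence of vertices in order along a geodesic of $X$.*
3. *The inclusion $P\to E$ and the orbit maps $P\to R$ are quasi-isometries for these metrics.*

*Proof.* Monotonicity of types gives (1). For (2), given a path $x=x_0,\dots,x_k=y$, put $y_0=x$ and $y_{i+1}=\mu(y_i,x_{i+1},y)$. These vertices lie in order on a geodesic, and $\mathcal W(y_i,y_{i+1})\subseteq\mathcal W(x_i,x_{i+1})$.

For (3), each member of $\mathcal L$ has a core in $R$ of $d_{\mathcal L}$-diameter at most one. Conversely, a joined pair lies in one of finitely many regions up to translation, and the group of that region is cocompact and lies in a member of $\mathcal L$. This deals with orbit maps. For $P\to E$, rewrite words using coset representatives. A representative subgroup conjugated by one of these has bounded diameter in $P$. ∎

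Write $N(P)$ for the group of automorphisms of $P$ induced by its normaliser in $G$. By Lemma 2.1(4), it contains $\mathrm{Inn}(P)$ with finite index.

For the rest of this section let $P$ be rigid, put $N=N(P)$, and let $\mathcal L$ consist of all proper canonical subgroups of $P$. The projection $p_0$ gives a homomorphism $P\to Z\otimes\mathbb Q$ which is the identity on $Z$. Average it over $N/\mathrm{Inn}(P)$ to obtain an $N$-equivariant such homomorphism $\rho$. Put
$$Z'=\rho(P),\qquad E(P)=Z'\rtimes N .$$
The map $p\mapsto(\rho(p),\mathrm{inn}(p))$ embeds $P$ as a finite-index normal subgroup of $E(P)$. The group $Z'$ centralises $P$ and contains $Z$ with finite index, and $N$ acts on $P$ in the given way.

Give $N$ the relative metric defined by the images of the representative subgroups. Since $Z\in\mathcal L$, the projection $E(P)\to N$ is a quasi-isometry. So is the projection $R=R_0\times R_1\to R_1$, where the factors correspond to $B_0$ and $B_1$. The group $\Gamma=\mathrm{Inn}(P)\cong p_1(P)$ acts freely on $R_1$ with finitely many orbits, and preserves $d=d_{\mathcal L}$.

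Call a pair in $R$, or its set of hyperplanes, *large* if its type is $P$, and *small* otherwise.

**Lemma 3.2.**

1. *A rectangle in $R$ with small sides has small diagonals.*
2. *There is a constant $\ell$ with the following property. If $(v,w)$ is a large pair in $R_1$, and $v',w'\in R_1$ are such that all of $\mathcal W(v',w')$ crosses all of $\mathcal W(v,w)$, then $|\mathcal W(v',w')|\le\ell$.*
3. *The space $(R_1,d)$ is hyperbolic, and its intervals are uniformly Hausdorff close to $d$-geodesics. Hence the relative metric on $N$ is hyperbolic.*

*Proof.* (1) By Lemma 2.1(2), the group of the diagonal lies virtually in $ZDD'$, where $D,D'\le P_1$ are orthogonal and lie in the groups of the sides. If both are non-trivial, use Lemma 2.5(1). Otherwise use Lemma 2.6.

(2) By Lemma 2.5(1), $H(v',w')$ is trivial. Regions with trivial group have bounded size.

(3) We apply Proposition 1.3 to intervals. The interval of a small pair has diameter at most one. Let $p\in I(x,y)$ and $c=\mu(x,y,z)$. Then $p'=\mu(x,p,c)$ lies in $I(x,z)$, and $p''=\mu(y,p,c)$ lies in $I(z,y)$. All of $\mathcal W(p,p')$ crosses all of $\mathcal W(p,p'')$. By (2), $p$ is boundedly close to $p'$ or $p''$. ∎

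## 4. Cylinders

We keep $P$ rigid and give $N=N(P)$ its relative metric.

**Proposition 4.1.** *There are a constant $C$ and an $N$-equivariant choice of finite sets $\mathrm{Cyl}(a,b)=\mathrm{Cyl}(b,a)\subset N$, containing $a$ and $b$, such that:*

- *(C1) $\mathrm{Cyl}(a,b)$ is within Hausdorff distance $C$ of a geodesic from $a$ to $b$;*
- *(C2) a ball of radius $r$ contains at most $C(r+1)$ of its points;*
- *(C3) for every $c$, at most $C$ of its points lie outside $\mathrm{Cyl}(a,c)\cup\mathrm{Cyl}(c,b)$.*

*Proof.* We first work in $R_1$. A *mark* of $(x,y)$ is a minimal large order-convex subset $\mathcal J=\mathcal W(v,w)$ of $\mathcal W(x,y)$. Here $x,v,w,y$ lie in order on a geodesic.

By Lemma 3.2(1), the comparability graph of $\mathcal J$ is connected. Deleting a maximal or minimal element leaves a small set. Hence $d(v,w)\le2$, and the label of such an extremal element occurs only once in $\mathcal J$. Hyperplanes with the same label are comparable. So if $J\le J'$ in $\mathcal J$ and $J'$ is maximal, then
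$$J'\text{ is the least element }\ge J\text{ of }\mathcal W(x,y)\text{ with its label.}\tag{4.1}$$
The dual statement holds for minimal elements.

*Step 1: boundedly many marks straddle a given $p\in I(x,y)$.* Here 'straddle' means having elements both in $\mathcal W(x,p)$ and in $\mathcal W(p,y)$.

By connectedness, such a mark contains a covering relation $K<K'$ with $K$ before $p$ and $K'$ after it. The labels of $K$ and $K'$ are equal or do not commute. So $K'$ is the first hyperplane after $p$ with its label, and there are boundedly many choices for it.

By (4.1), a maximal element above $K'$ is determined by its label. By connectedness, (4.1) and its dual, the remaining extremal elements are then found by a bounded sequence of choices from bounded sets. The extremal elements determine the mark.

*Step 2: boundedly many marks have a given value of $k=d(x,v)$.* Choose $x=p_0,\dots,p_n=y$ as in Lemma 3.1(2), with $n=d(x,y)$.

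Suppose that $\mathcal J\subseteq\mathcal W(x,p_i)$. Every hyperplane separating $\mu(x,v,p_i)$ from $v$ crosses all of $\mathcal J$. So $k\le i+\ell$. Symmetrically, if $\mathcal J\subseteq\mathcal W(p_i,y)$ then $d(w,y)\le n-i+\ell$, and so $i\le k+\ell+2$. Being large, $\mathcal J$ lies in no single set $\mathcal W(p_i,p_{i+1})$. Hence it straddles some $p_i$ with $|i-k|\le\ell+3$, and Step 1 applies.

*Step 3: cylinders in $R_1$.* A *position* of $\mathcal J$ is a vertex $v'\in R_1$ such that $\mathcal W(v',w')=\mathcal J$ for some $w'$. By connectedness, $v'$ is on the same side as $v$ of all members of $\mathcal J$, or of none. In the first case all of $\mathcal W(v,v')$ crosses all of $\mathcal J$. In the second case the same holds with $w$ in place of $v$. So every position is within $\ell$ edges of $v$ or $w$.

Let $c(x,y)$ consist of $x$, $y$ and all positions of marks of $(x,y)$. This is symmetric and $\Gamma$-equivariant. Each set $\mathcal W(p_i,p_{i+2})$ is large and so contains a mark. With Lemma 3.2(3), this gives (C1). Step 2 gives (C2). A mark not straddling $\mu(x,y,z)$ is a mark of $(x,z)$ or of $(z,y)$, so Step 1 gives (C3).

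*Step 4: passing to $N$.* Choose $\Gamma$-equivariant maps $\kappa\colon N\to R_1$ and $\lambda\colon R_1\to N$. They are coarsely inverse quasi-isometries. Put
$$\mathrm{Cyl}(a,b)=\{a,b\}\cup\bigcup_{n\Gamma\in N/\Gamma}n\,\lambda\bigl(c(\kappa(n^{-1}a),\kappa(n^{-1}b))\bigr).$$
This is well defined and $N$-equivariant. Properties (C2) and (C3) pass to the finite union, and (C1) follows from the Morse lemma. ∎

## 5. Finite subgroups

Balls in a relative metric may be infinite, so we need to control the finite subgroups they contain.

**Proposition 5.1.** *Let $P$ be canonical and normal of finite index in a group $E$ which acts on it by elements of $N(P)$. Let $\mathcal L$ be an $E$-invariant family. For every $r$ there are $r'$ and a finite list of finite subgroups of $E$ such that each finite subgroup in the relative ball of radius $r$ is conjugate to one on the list, by an element of length at most $r'$.*

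*Proof.* A star denotes the ultrapower for a fixed non-principal ultrafilter on $\mathbb N$. Let $E_{\mathcal L}\le E^*$ be the group of elements of finite relative length. It suffices to show that every finite subgroup of $E_{\mathcal L}$ is conjugate within $E_{\mathcal L}$ into $E$.

Indeed, if the proposition fails, enumerate the finite subgroups of $E$. Choose $F_n$ in the ball of radius $r$ which is not conjugate to any of the first $n$ by an element of length at most $n$. These groups have order at most $[E:P]$, so their ultraproduct is a counterexample.

We induct on the family. If $\mathcal L=\{1\}$, then $E_{\mathcal L}=E$. Let $\mathcal L^+$ be obtained from $\mathcal L$ by adding the $E$-conjugates of a subgroup $K$ whose proper canonical subgroups all lie in $\mathcal L$. We must show that a finite group $F\le E_{\mathcal L^+}$ fixes a point of
$$\Omega=E_{\mathcal L^+}/E_{\mathcal L}.$$

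A *direction* is a subgroup $U=eK^*e^{-1}$ with $e\in E_{\mathcal L^+}$. We say that it is *present* at $eE_{\mathcal L}$. A *$U$-move* takes a point $\omega$ at which $U$ is present to $u\omega$, for some $u\in U$. A *$U$-block* is an equivalence class under moves in directions other than $U$. These definitions are algebraic, so all of $E_{\mathcal L^+}$ permutes directions and blocks.

Let $R$ be a core of $P$. By Lemma 3.1(3), $\Omega$ is also the set of vertices of $R^*$ at finite $d_{\mathcal L^+}$-distance from $R$, modulo finite $d_{\mathcal L}$-distance. This identification is equivariant for $P^*\cap E_{\mathcal L^+}$. Each direction $U$ has a core $R_U$ among these vertices, with gate map $\pi_U$. Put $d_U(x,y)=d_{\mathcal L}(\pi_Ux,\pi_Uy)$. By Lemmas 2.1(4) and 3.1(1), this does not depend on the core.

*Step 1: $x$ and $y$ lie in the same $U$-block if and only if $d_U(x,y)$ is finite.*

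A $V$-move with $V\ne U$ is represented by two vertices in a core of $V$. The pair of their gates in $R_U$ has type contained in $U\cap V$. This is a proper subgroup of $U$, since conjugate canonical subgroups cannot be strictly nested. So the gates are at distance at most one.

Conversely, divide a geodesic from $x$ to $y$ into finitely many steps, using Lemma 3.1(2) for $\mathcal L^+$. Consider a step whose type $V$ is not in $\mathcal L^*$. By Lemma 2.1(1), it is a $V$-move, and its ends are boundedly many edges from a core of $V$. If $V=U$, its $d_{\mathcal L}$-length is therefore at most $d_U(x,y)$ plus a constant. When this is finite, the step does not move the point of $\Omega$. This proves Step 1.

The argument also shows that any two points are joined by finitely many moves. So they are separated by finitely many directions, and by at least one if they are distinct. Furthermore blocks are convex in $R^*$, and $U$ permutes the $U$-blocks transitively.

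*Step 2: distinct directions $U,V$ are independent or nested.* *Independent* means that every $U$-block meets every $V$-block. *Nested* means that $\Omega=\sigma\cup\tau$ for some $U$-block $\sigma$ and $V$-block $\tau$.

Suppose that $U$ and $V$ commute. The group $V$ preserves the $U$-block of a point where it is present. Hence it preserves all $U$-translates of that block, which are all the $U$-blocks. Since $V$ is transitive on $V$-blocks, the directions are independent.

In general, let $\sigma$ be the $U$-block containing $R_V$, and let $\tau$ be the $V$-block containing $R_U$. Suppose that $x\notin\sigma\cup\tau$. Consider the hyperplanes between $\pi_Ux$ and its gate in $\pi_U(R_V)$. They cross $R_U$ and separate $x$ from $R_V$. Their type is $U$, since these two vertices are at infinite $d_{\mathcal L}$-distance.

Symmetrically we obtain a set of hyperplanes of type $V$ which cross $R_V$ and separate $x$ from $R_U$. A member of the first set crosses a member of the second, because $x$, $R_U$ and $R_V$ together meet all four quadrants. By Lemma 2.5(2), $U$ and $V$ commute.

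*Step 3: a finite subgroup of $E_{\mathcal L^+}$ normalising $U$ fixes a $U$-block.*

After conjugating, $U=K^*$. By Step 1 and Lemma 3.1, the blocks form the coset space of $K^*$ by its elements of finite length relative to the proper canonical subgroups of $K$.

If $K$ is decomposable, there is only one block.

If $K$ is abelian, the coset space is the quotient of the rational vector space $K^*/K$ by a sum of subspaces $L^*/L$. The action is affine, so we may average an orbit.

If $K$ is rigid, the coset space is $N(K)^*$ modulo finite distance. To check that the actions agree, use Lemma 2.1(4) to write a normalising element as $kce$, with $k\in K^*$, $c\in(P\cap K^\perp)^*$ and $e\in E$. Here $e$ fixes the block of the base point, while $c$ fixes all blocks and centralises $K^*$. So the element acts through its image in $N(K)^*$. A finite group of isometries of a hyperbolic graph has an orbit of uniformly bounded diameter. With Lemma 3.2(3), this gives a fixed block.

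*Step 4: the fixed point.* Choose an $F$-orbit $S\subset\Omega$ for which the finite set $\mathcal U$ of separating directions is smallest. Suppose that $\mathcal U\ne\emptyset$.

Let $D$ be the intersection of all blocks containing $S$. It is convex and $F$-invariant. It meets every block of every $U\in\mathcal U$. For some geodesic between points of $S$ passes through a point $\omega\in D$ at which $U$ is present, and then $U\omega\subseteq D$.

We find a non-empty finite $F$-invariant set of pairwise intersecting blocks of directions in $\mathcal U$. If these directions are pairwise independent, take the $F$-orbit of a block given by Step 3.

Otherwise consider all blocks occurring in a covering $\Omega=\sigma\cup\tau$ by blocks of two distinct directions in $\mathcal U$. Each meets $S$, so there are finitely many. Take those maximal under inclusion. In any such covering $\sigma\cap\tau\neq\emptyset$, since no move changes blocks in two directions. So a block disjoint from $\sigma$ is strictly contained in $\tau$. Hence the maximal blocks intersect pairwise.

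By Helly's property, the chosen blocks and $D$ have a common point. Its orbit is separated by fewer directions than $S$, a contradiction. So $S$ is a single point. ∎

*Remark.* Taking $E=G$, $P=H$ and the family of all canonical subgroups shows that $G$ has finitely many conjugacy classes of finite subgroups.

## 6. Lifting triangles

**Proposition 6.1.** *Let $P$ be rigid and $N=N(P)$. There are a constant $M$, finite subgroups $F_1,\dots,F_k$ of $N$, and a possibly infinite set $T$ with the following properties. To each $t\in T$ are attached indices $i,j$, a subgroup $F_t\le F_i$, and an element $g_t\in N$ of length at most $M$ with $g_t^{-1}F_tg_t\le F_j$. Write $\theta_t\colon F_t\to F_j$ for this conjugation, and put*
$$V=\langle\,F_1*\dots*F_k,\ T\mid t^{-1}ft=\theta_t(f)\ \ (t\in T,\ f\in F_t)\,\rangle .$$
*The homomorphism $\pi\colon V\to N$ which is the inclusion on each $F_i$ and sends $t$ to $g_t$ has a set-theoretic section $s$ such that:*

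1. *$|s(n)|\le M(|n|+1)$, where length in $V$ is measured in $T\cup\bigcup F_i$;*
2. *$s(a)s(b)s(ab)^{-1}$ is a product of $M$ conjugates of elements of $\ker\pi$ of length at most $M$.*

*Proof. Slices.* By (C1), there is $\varepsilon>0$ such that for all $u,v\in\mathrm{Cyl}(a,b)$,
$$d(a,u)+d(u,b)\le d(a,b)+\varepsilon,\qquad d(u,v)\le|d(a,u)-d(a,v)|+\varepsilon .$$
Write $u\ll v$ if $d(u,v)>3\varepsilon$ and $d(a,u)<d(a,v)$. Exchanging $a$ and $b$ reverses this relation. Counting within the cylinder, put
$$\mathrm{ht}(u)=\#\{v:v\ll u\}-\#\{v:u\ll v\}.$$
The *slices* are the non-empty level sets of $\mathrm{ht}$, in increasing order. If $d(a,v)>d(a,u)+3\varepsilon$, then $\mathrm{ht}(v)>\mathrm{ht}(u)$. By (C1), it follows that the union of two consecutive terms in the sequence
$$\{a\},\ \text{first slice},\ \dots,\ \text{last slice},\ \{b\}$$
has diameter at most some constant $r$.

Let $\Lambda$ be the graph whose vertices are the non-empty finite subsets of $N$ of diameter at most $r$, and whose edges are strict inclusions. Inserting these unions into the sequence, and omitting immediate repetitions, gives a path $\gamma(a,b)$ in $\Lambda$. The construction is equivariant and compatible with reversal. By (C2), the length of the path is at most linear in $d(a,b)+1$.

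*Triangles.* Given $a,b,c$, let $\mathcal E$ consist of these points, a centre of their geodesic triangle, and all points lying in just one of the three cylinders. By (C3), $\mathcal E$ has bounded size. Call a slice *good* if its distance from $\mathcal E$ exceeds a sufficiently large constant. By (C2), boundedly many slices are not good.

A good slice lies near one leg of the triangle, say that of $a$. A large ball about it misses $\mathrm{Cyl}(b,c)$ and $\mathcal E$. So $\mathrm{Cyl}(a,b)$ and $\mathrm{Cyl}(a,c)$ agree on that ball. The difference in height between two nearby points depends only on the ball, since distant points contribute equally to both heights.

Thus $\gamma(a,b)$ and $\gamma(a,c)$ have the same good slices along this leg. These occur in the same order: for nearby slices this follows from the height differences, and for distant ones from the distance to $a$. Between successive good slices the two paths coincide, unless a slice which is not good intervenes. Hence the loop $\gamma(a,b)\gamma(b,c)\gamma(c,a)$ is a product of boundedly many conjugates of loops of bounded length.

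*Labels.* If a vertex $\sigma$ of $\Lambda$ contains $1$, then its stabiliser is a finite subgroup contained in $\sigma$. Apply Proposition 5.1 to $E(P)$ and project to $N$. We obtain finite subgroups $F_1=1,F_2,\dots,F_k$ and an equivariant assignment $\sigma\mapsto n_\sigma F_{i(\sigma)}$, with $n_\sigma$ boundedly close to $\sigma$. We may arrange that $\{n\}\mapsto nF_1$.

Let $T$ contain one edge $t=(\sigma\subset\sigma')$ from each orbit, chosen so that $\sigma$ is assigned a trivial coset $F_i$. Let $g_tF_j$ be the coset assigned to $\sigma'$, and let $F_t$ be the stabiliser of the edge. Label the edge $nt$ by
$$(n_{n\sigma}^{-1}n)\cdot t\cdot\bigl((ng_t)^{-1}n_{n\sigma'}\bigr)\in F_i\,t\,F_j\subset V,$$
and label its reverse by the inverse. The relations of $V$ make this well defined.

The label of a path from $\sigma$ to $\sigma'$ maps under $\pi$ to $n_\sigma^{-1}n_{\sigma'}$. The label of a path between singletons is unchanged by translation. Let $s(n)$ be the label of $\gamma(1,n)$. Both assertions follow. ∎

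## 7. Solving equations

A *system* consists of finitely many variables and equations. Each variable $x$ has a canonical *range* $P_x$. A *term* is an expression $(gxg^{-1})^{\pm1}$ with $g\in G$, and its range is $gP_xg^{-1}$. Each equation has a canonical *ambient group* $K$. It states that a product of constants from $K$, and of terms with ranges in $K$, is trivial.

To *reduce* a system is to compute finitely many systems, at least one of which is solvable if and only if the original is.

We fix representatives of the finitely many conjugacy classes of canonical subgroups. For each of these we also fix representatives of the conjugacy classes of its own canonical subgroups. Their generators, the finite quotients and transversals used below, and the data $M,F_i$ of Proposition 6.1 form a finite table, which is built into the algorithm. Membership in a parabolic subgroup is decidable by normal forms in $A$. So an element conjugating a given canonical subgroup to its representative can be found by search.

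Order the $G$-conjugacy classes of canonical subgroups linearly, refining inclusion. Suppose that $P$ represents the largest non-abelian class among the ranges and ambient groups of a system. After conjugating, all ranges and ambient groups in this class equal $P$. Variables of range $P$ then occur only in equations with ambient group $P$, and in terms $\alpha(x)^{\pm1}$ with $\alpha\in N(P)$. To *eliminate* $P$ is to reduce to systems in which it no longer occurs, introducing only proper canonical subgroups of $P$.

**Lemma 7.1.** *A decomposable $P$ can be eliminated.*

*Proof.* For canonical $K\le P$, the product of the groups $K\cap Q_i$, for $0\le i\le m$, has finite index in $K$ by Lemma 2.1.

Branching over cosets, substitute $cx_0\cdots x_m$ for each variable of range $P$, where $x_i$ has range $Q_i$. In equations with ambient group $P$, replace each term $y$ of proper range $K$ by $cy_0\cdots y_m$, where $c\in K$ and $y_i$ has range $K\cap Q_i$. Add the equation $y=cy_0\cdots y_m$, with ambient group $K$.

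The $Q_i$ are normal, commute with one another, and are permuted by $N(P)$. So each equation with ambient group $P$ can be rearranged as $cw_0\cdots w_m=1$, where $w_i$ is a product of terms with ranges in $Q_i$. If $c\notin Q_0\cdots Q_m$, discard this branch. Otherwise absorb $c$ into the $w_i$.

For $i\ge1$, an element of $Q_i$ lying in the product of the other factors is central. So the equation is equivalent to
$$w_i=z_i\quad(1\le i\le m),\qquad w_0z_1\cdots z_m=1,$$
with new variables $z_i$ of range $Q_i\cap Z$. These equations have proper ambient groups. ∎

**Lemma 7.2.** *Let $P$ be rigid. An equation with ambient group $P$, all of whose terms have proper range, can be replaced by a computable finite disjunction of sets of equations with proper ambient groups. New variables are allowed, and the condition on the original variables is unchanged.*

*Proof.* Write the equation as $y_1c_1\cdots y_rc_r=1$, where the term $y_i$ has range $K_i$. Let $O$ be a set of representatives of the $P$-orbits in the core $R$. Conjugating terms by constants, we may assume that $K_i$ has a core in $R$ containing some $o_i\in O$.

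Suppose that the equation holds, and put $g_i=y_1c_1\cdots y_ic_i$. Form a closed polygon in $R$ as follows, with indices taken cyclically. Go from $g_{i-1}o_i$ to $g_{i-1}y_io_i$ in one step. Then go to $g_io_{i+1}$ along a translate of a fixed edge path. Every step is small, and the number of steps is computable from the equation.

The vertices of the polygon generate a finite CAT(0) cube complex $\mathfrak M$ of computably bounded size. The hyperplanes of $X$ belonging to one edge of $\mathfrak M$ all separate the ends of a single step. So the edges of $\mathfrak M$ are small. By Lemma 3.2(1), so are the diagonals of its squares. Replace each step by a geodesic in $\mathfrak M$.

Write each vertex as $v=p_vo_v$ with $p_v\in P$ and $o_v\in O$. For an oriented edge $e=(v,w)$, put $h_e=p_v^{-1}p_w$. Then:

- the product of the $h_e$ around a square, or along an edge and back, is $1$;
- the product along the step belonging to $y_i$ is $y_i$;
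- the product along the following fixed path is $c_i$.

Conversely, any elements $h_e\in P$ satisfying these relations imply the original equation, because $\mathfrak M$ is simply connected.

By Lemma 2.1(1), we have $h_e=x_ec_e$ with $x_e\in D_e=H(o_v,h_eo_w)$, where $D_e$ and $c_e$ come from fixed finite lists. Regard $x_e$ as a variable of range $\overline{D_e}$.

Each of the relations above, except those along fixed paths, follows edges $e_1,e_2,\dots$ inside a region whose group has proper closure. Translate so that the first vertex is in $O$, and call this group $D$. By induction on $j$,
$$h_{e_1}\cdots h_{e_{j-1}}\in D\,c_{e_1}\cdots c_{e_{j-1}},$$
and the conjugate of $D_{e_j}$ by this product of constants lies in $D$. So moving constants to the right gives an equation with ambient group $\overline D$. Along the fixed paths all the $D_e$ are trivial, and the relation is an identity between constants.

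Now list all possibilities for $\mathfrak M$, the paths in it, the pairs $(D_e,c_e)$ and the groups $D$. Keep those for which the relations have the form just described. This is the required disjunction. ∎

**Lemma 7.3.** *A rigid $P$ can be eliminated.*

*Proof.* Put $E=E(P)=Z'\rtimes N$ and $\Phi=E/P$. The action of $E$ on $Z'$ factors through the finite group $\Phi$.

A *short expression* is a product of constants in $E$ and terms whose ranges are proper subgroups of $P$. Its image in $\Phi$ is determined by its constants, and its image in $N$ has computably bounded length. After moving constants to one side, an equation between short expressions is either false in $\Phi$ or of the kind treated in Lemma 7.2. So it suffices to reduce to such equations.

Regard the equations with ambient group $P$ as equations in $E$. Introducing unknowns for letters and partial products, rewrite them as triangular equations $u_au_b=u_c$ together with side conditions. Each side condition says either that $u_a\in P$, or that $u_a$ equals a given short expression.

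Take the data of Proposition 6.1. The *kind* of a letter $t$ consists of $i,j,F_t,\theta_t$ and the image of $g_t$ in $\Phi$. There are finitely many possible kinds. A *pattern* consists of:

- a finite set of letters with kinds, defining a virtually free group $V_0$ by the presentation in Proposition 6.1, and a homomorphism $q\colon V_0\to\Phi$ agreeing with these kinds and with the natural maps on the $F_i$;
- for each triangular equation, words $r_1,\dots,r_M$ in $V_0$ of length at most $M$;
- for each side condition equating $u_a$ with a short expression, a word $w_a$ of length at most $M(l_a+1)$, where $l_a$ bounds the length in $N$ of that expression;
- for each $a$, an element $q_a\in\Phi$ and a coset $\zeta_aZ\subset Z'$, such that $\zeta_aq_a$ is trivial in $\Phi$ whenever $u_a$ is required to lie in $P$.

We allow at most one letter of each kind besides those occurring in the chosen words. So there are finitely many patterns. A pattern is *admissible* if the following system, with separate unknowns $y_j$ for each triangular equation, is solvable in $V_0$:
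$$v_av_bv_c^{-1}=\prod_{j=1}^My_jr_jy_j^{-1},\qquad v_a=w_a,\qquad q(v_a)=q_a.\tag{7.1}$$
Admissibility is decidable by Theorem 1.4.

Every element of $N$ of length at most $M$ is a value of one of finitely many short expressions. Indeed $\mathrm{inn}(k)=\rho(k)^{-1}k$ in $E$, and $Z$ has finite index in $Z'$. For each admissible pattern, choose in all possible ways one such expression $\tau_t$ for each letter, in new variables and with the prescribed image in $\Phi$. Also put $z_a=\zeta_az'_a$, where $z'_a$ is a new variable of range $Z$. Impose the equations
$$\tau_t^{-1}f\tau_t=\theta_t(f)\ \ (f\in F_t),\qquad r_j(\tau)=1,\qquad z_a\cdot q_a(z_b)=z_c.\tag{7.2}$$
For each word $w_a$, also equate $z_aw_a(\tau)$ with its short expression. All of these are equations between short expressions.

Suppose that they hold. Then $t\mapsto\tau_t$ defines a homomorphism $\pi'\colon V_0\to E$ which lifts $q$ and kills the $r_j$. Take a solution of (7.1) and put $u_a=z_a\pi'(v_a)$. These elements satisfy the triangular equations and the side conditions.

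Conversely, take a solution $u_a=z_an_a$ with $z_a\in Z'$ and $n_a\in N$. By Proposition 6.1, the elements $s(n_a)$ solve a system of the form (7.1) in $V$, with every $r_j\in\ker\pi$. Retain the letters occurring in the $r_j$ and $w_a$. Send every other letter to one chosen letter of the same kind. This defines a homomorphism $V\to V_0$ over $\Phi$ which fixes those words, so the resulting pattern is admissible. The values $\tau_t=g_t$ and the given $z_a$ satisfy the new equations. ∎

**Theorem 7.4.** *The Diophantine problem for $G$ is decidable.*

*Proof.* Given equations over $G$, branch over the cosets of $H$ containing the unknowns. Move the constants to one side, and discard any branch that fails in $G/H$. Each remaining branch is a system whose ranges and ambient groups all equal $H$.

Use Lemmas 7.1 and 7.3 to eliminate the non-abelian classes of canonical subgroups in decreasing order. This ends after finitely many rounds, with finitely many systems. In each of them the ranges and ambient groups are finitely generated free abelian, and the terms are explicit homomorphisms. These are systems of linear equations over $\mathbb Z$, so their solvability is decidable. ∎

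Right-angled Artin and Coxeter groups are virtually compact special [HW], and this property is a commensurability invariant. Corollary B follows.
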